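# Higher rank rigidity without isometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rank rigidity theorem of Ballmann, Burns–Spatzier, Eberlein–Heber and Watkins assumes that a dense set of geodesics is recurrent modulo isometries. We prove a rank rigidity theorem that involves no group and no curvature bound. Let $M^n$ be complete, simply connected, irreducible, without focal points, and of rank $k\ge2$. If a dense set of geodesic rays carries $n-k$ independent Jacobi fields tending to zero, then $M$ is symmetric. The number $n-k$ is sharp: for all $k\geq 2$ and $n\ge k+3$, the statement fails for $n-k-1$, even in nonpositive curvature with bounded geometry.

## 1. Introduction

Throughout, $M$ is a complete, simply connected, smooth Riemannian $n$-manifold without focal points. The *rank* of a vector $v\neq0$ is the dimension of the space of parallel Jacobi fields along the geodesic $\gamma_v$. The rank $k$ of $M$ is the minimum of these numbers. We assume $k\ge2$ and put $m=n-k$.

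Call $M$ *standard* if it is a Riemannian product of a Euclidean space, symmetric spaces of noncompact type, and manifolds of rank one. Any of these may be absent. An irreducible standard manifold of rank at least two is symmetric.

### Previous results

Ballmann [1] and Burns–Spatzier [6], building on [3, 4], proved that $M$ is standard if it has bounded nonpositive curvature and a quotient of finite volume. Eberlein–Heber [8] proved this for nonpositive curvature under the *duality condition*, which says that the vectors recurrent modulo $\operatorname{Isom}(M)$ are dense in $SM$. Watkins [16] proved it for manifolds without focal points, again under the duality condition. To my knowledge this is the most general previous result for manifolds without focal points.

Some results avoid the duality condition. Heber [11] treated homogeneous Hadamard manifolds. Stadler [15] proved rigidity for locally compact CAT(0) spaces in which every geodesic lies in a $k$-flat, provided the Tits boundary has dimension $k-1$ and some $k$-flat is periodic. Both results still use isometries. Bettiol–Schmidt [5] need no hypothesis beyond completeness, but only in dimension three. These three theorems are complementary to ours.

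### New results

**Definition.** A vector $v\ne0$ is *contracting* if $\gamma_v$ carries $n-k$ linearly independent Jacobi fields $J$ with $|J(t)|\to0$ as $t\to+\infty$.

No rate of decay and no uniformity are required. We write $M(\infty)$ for the visual boundary.

**Theorem A.** *If the contracting vectors are dense in $SM$, then $M$ is standard. More generally, it suffices that they be dense in $\{v\in SM:\gamma_v(\infty)\in U\}$ for some open set $U\subset M(\infty)$ containing both endpoints of some geodesic.*

Regular vectors in a symmetric space of noncompact type are contracting. So the hypothesis characterizes the symmetric spaces among irreducible manifolds of higher rank without focal points. It does not imply the duality condition. For example, it holds for every product of simply connected surfaces of curvature $\le-1$, and such a product may have no nontrivial isometries.

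Theorem A contains Watkins' theorem. To state this in a stronger form, say that $v\in SM$ *has a limit of rank $k$* if there are $t_i\to\infty$ and linear isometries $\iota_i:\mathbb R^n\to T_{\gamma_v(t_i)}M$, with $\iota_ie_1=\dot\gamma_v(t_i)$, such that the metrics $(\exp\circ\,\iota_i)^*g$ converge in $C^\infty_{\rm loc}$ to a Riemannian metric in which the geodesic $te_1$ has rank $k$. A recurrent vector of rank $k$ has this property, the limit being $M$ itself.

**Corollary B.** *Suppose the vectors having a limit of rank $k$ are dense in $O\cup(-O)$ for some nonempty open $O\subset SM$. Then $M$ is standard. In particular, this holds if the recurrent vectors are dense in some nonempty open set of vectors of rank $k$.*

For analytic metrics, much less is needed.

**Theorem C.** *Let $M$ be real analytic. Suppose the set of $v\in SM$ for which both $v$ and $-v$ are contracting has positive measure, or is dense in some nonempty open set. Then $M$ is standard.*

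Finally, the hypothesis of Theorem A cannot be dropped, and the number $n-k$ cannot be lowered.

**Theorem D.** *For every $k\ge2$ and $n\ge k+3$ there is a Hadamard $n$-manifold of bounded geometry with the following properties.*

1. *It has rank $k$, and every geodesic lies in a $k$-flat.*
2. *Its holonomy group is $SO(n)$ and it is not symmetric. In particular it is not standard.*
3. *An open dense set of geodesic rays carries $n-k-1$ independent Jacobi fields that decay exponentially.*

Singular counterexamples to rank rigidity without a group action are due to Ballmann–Brin [2], and their construction suggested ours. I have not found smooth examples in the literature. The examples in Theorem D are not analytic, and I do not know whether analytic ones exist.

### Method

As in [1], we finish with the Berger–Simons holonomy theorem. The distribution $\mathcal D$ in §5 corresponds to the level sets of the first integrals of [4]. The main new step is the proof that $\mathcal D$ is integrable. The Wronskians of two infinitesimal deformations of a flat plane form a Killing field on that plane, and the obstruction to integrability is its rotational part. We show that this part vanishes by an argument inside one plane (§4).

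## 2. Preliminaries

Our convention is $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$. Geodesics have arbitrary constant speed. We identify $T_vTM$ with pairs $(x,y)$ of horizontal and vertical components. Such a pair corresponds to the Jacobi field with $J(0)=x$, $J'(0)=y$.

We use the following standard facts about manifolds without focal points [7, 9, 10, 13]. None of them involves isometries.

**(N1)** If $J\neq0$ is a Jacobi field with $J(0)=0$, then $|J|$ is increasing on $[0,\infty)$. Each $\exp_p$ is a diffeomorphism.

**(N2)** The Jacobi fields along $\gamma_v$ that are bounded on $[0,\infty)$ are called *stable*. They form an $n$-dimensional space, which depends continuously on $v$ and is the limit as $t\to\infty$ of the spaces $\{J:J(t)=0\}$. A nonzero stable field has positive, nonincreasing norm on $\mathbb R$. *Unstable* fields are defined by reversing time. A Jacobi field bounded on $\mathbb R$ is parallel.

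**(N3)** Two geodesics at bounded distance for all $t\in\mathbb R$ bound a flat, totally geodesic strip, possibly of width zero.

**(N4)** The map $v\mapsto\gamma_v(\infty)$ is continuous and restricts to a homeomorphism $S_pM\to M(\infty)$ for each $p$. In particular it is open. If $v_i\to v\neq 0$ and $t_i\to\infty$, then the direction from $p$ to $\gamma_{v_i}(t_i)$ converges to the direction from $p$ to $\gamma_v(\infty)$.

Let $R_v(t)$ be the symmetric operator $R(\cdot,\dot\gamma_v(t))\dot\gamma_v(t)$, transported to $T_{\pi v}M$ along $\gamma_v$. The initial values of the parallel Jacobi fields form the space
$$F(v)=\bigcap_t\ker R_v(t).$$
Put $\mathcal R=\{v\in TM\setminus0:\dim F(v)=k\}$.

For $v\in\mathcal R$, finitely many times $t_j$ suffice in this intersection. For $u$ near $v$, the kernel of $\sum_jR_u(t_j)^2$ has dimension at most $k$ and contains $F(u)$, so it equals $F(u)$. Thus $\mathcal R$ is open and $F$ is a smooth vector bundle over $\mathcal R$. It is analytic if $M$ is.

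The next lemma replaces curvature bounds.

**Lemma 1.** *Let $J,I$ be Jacobi fields along a geodesic, with Wronskian $c=\langle J',I\rangle-\langle J,I'\rangle$. Then*
$$\max_{[0,1]}|J|\le|J(0)|+|J(1)|,\qquad |c|\le\pi\max_{[0,1]}\bigl(|J|^2+|I|^2\bigr).$$

*Proof.* Write $J$ as the sum of a Jacobi field vanishing at $0$ and one vanishing at $1$. The first inequality then follows from (N1).

For the second, assume $c\ne0$. In a parallel orthonormal frame, let $Z(t)$ be a matrix whose columns form a basis of the stable fields. By (N2), $Z$ is invertible and $Z^TZ'$ is symmetric. Write $J=Zx$ and $I=Zy$. The vectors $a=Z^TZx'$ and $b=Z^TZy'$ are constant, since their entries are Wronskians. Moreover $c=a\cdot y-b\cdot x$.

Put $f=a\cdot x+b\cdot y$. Then, with the complex bilinear dot product,
$$f'=|Z^{-T}a|^2+|Z^{-T}b|^2,\qquad f+ic=\bigl(Z^{-T}(a-ib)\bigr)\cdot(J+iI).$$
Cauchy–Schwarz gives $f^2+c^2\le f'\,(|J|^2+|I|^2)$. Hence
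$$\int_0^1\frac{|c|\,dt}{|J|^2+|I|^2}\le\int_0^1\frac{|c|f'}{f^2+c^2}\,dt\le\pi.\qquad\square$$

**Lemma 2.** *(a) If $v$ is contracting, then on every tail $\gamma_v|_{[t_0,\infty)}$ the space of parallel Jacobi fields has dimension $k$. In particular $v\in\mathcal R$. Moreover, every stable field normal to $F(v)$ tends to zero.*

*(b) The contracting vectors form a $G_\delta$ set.*

*Proof.* (a) If $J\to0$ and $X$ is a parallel Jacobi field on a tail, then $\langle J,X\rangle$ is affine and tends to $0$, so it vanishes. Fields tending to zero are stable, so their values at any point span a space of dimension at least $m$. The assertions follow by counting dimensions.

(b) Let $Z_v(t)$ send $x\in T_{\pi v}M$ to $J(t)$, where $J$ is the stable field with $J(0)=x$. The forms $Z_v(t)^TZ_v(t)$ decrease to a limit whose kernel corresponds to the fields tending to zero. So $v$ is contracting exactly when the $m$-th smallest singular value of $Z_v(t)$ has infimum $0$ over $t$. This singular value is continuous in $v$. (If $m=0$, every vector is contracting.) $\square$

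## 3. Flat planes and their Jacobi fields

This section uses none of the hypotheses of Theorems A and C.

For $Y\in T_{\pi v}M$, let $v_Y$ be the parallel translate of $v$ along $\gamma_Y$ to $\exp Y$. Define
$$\varphi_{v,Y}:\mathbb R^2\to M,\qquad \varphi_{v,Y}(t,s)=\gamma_{v_{sY}}(t).$$
A map $\varphi$ from a planar domain is *affine* if $\nabla d\varphi=0$. Let $\widetilde F$ be the distribution $\widetilde F_v=\{(x,0):x\in F(v)\}$ on $\mathcal R$. The following local lemma is essentially in [3] and [16, §3].

**Lemma 3.** *The distribution $\widetilde F$ is integrable. Near $v$, its leaf is $\{v_Y:Y\in F(v)\text{ small}\}$, and for such $Y$ the map $\varphi_{v,Y}$ is affine on $\mathbb R\times[0,1]$. The bundle $F$ is parallel along the leaves. Moreover, $R(x,y)z\in F(v)$ and $R(v,y)z=0$ for all $x,y,z\in F(v)$.*

*Proof.* A curve tangent to $\widetilde F$ gives a geodesic variation with parallel variation fields. Its geodesics therefore stay at bounded distance from each other.

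Apply this to the commutator curve $c(\varepsilon)$, $\varepsilon\geq0$, of the flows of two sections of $\widetilde F$, with $c(0)=v$ and $c'(0)$ equal to their bracket. By (N3), $d(\gamma_{c(\varepsilon)}(t),\gamma_v(t))$ is independent of $t$. So the Jacobi field corresponding to $c'(0)$ has constant norm and is parallel. This proves integrability.

Let $u$ be near $v$ in its leaf, with footpoint $\exp Y$. By (N3), $u=v_Y$, $Y\in F(v)$, and $\varphi_{v,Y}$ is affine on $\mathbb R\times[0,1]$. The leaf is $k$-dimensional and projects immersively, so these $Y$ fill a neighbourhood of $0$ in $F(v)$.

This holds at every point of the leaf. Hence the leaf projects locally onto a totally geodesic submanifold with tangent spaces $F$, and the leaf itself is a parallel vector field on that submanifold. Thus $F$ is parallel, $R(F,F)F\subset F$, and $R(F,F)v=0$. The pair symmetry of $R$ now gives $R(v,F)F=0$. $\square$

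Fix $v\in\mathcal R$ and $Y\in F(v)\setminus\mathbb Rv$, and put $\varphi=\varphi_{v,Y}$. We also write $v,Y$ for the coordinate fields $\partial_t,\partial_s$, and $\ell_s$ for the line $\mathbb R\times\{s\}$. Consider vector fields $J$ along $\varphi$ satisfying
$$\nabla_a\nabla_bJ=R(a,J)b\qquad\text{for all constant vectors }a,b\in\mathbb R^2.\tag{1}$$

Suppose $\varphi$ is affine, and (1) holds, on a closed convex domain $D$. Then $J$ is a Jacobi field along every segment in $D$. By (N1), for $x,y\in D$,
$$J(x)=0\ \Longrightarrow\ \langle\nabla_{y-x}J,J\rangle(y)\ge0.\tag{2}$$
If $J$ vanishes on a complete line of direction $w$, let $x$ tend to each end of that line. Then (2) shows that $|J|$ is constant on every parallel line in $D$. So by (N2),
$$J=0\text{ on a line of direction }w\ \Longrightarrow\ \nabla_wJ=0\text{ on }D.\tag{3}$$

**Proposition 4.** *We have $v_{sY}\in\mathcal R$ for all $s$. The map $\varphi$ is affine on $\mathbb R^2$, and the spaces $F(\partial_t\varphi)$ form a parallel bundle $F$ along $\varphi$. Let $V$ be the space of solutions of (1) normal to $F$. Then:*

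*(a) For every $s$, restriction is an isomorphism from $V$ onto the $2m$-dimensional space of Jacobi fields along $\ell_s$ normal to $F$.*

*(b) The subspaces $E^+,E^-\subset V$ of fields that are stable, respectively unstable, along $\ell_s$ do not depend on $s$, and $V=E^+\oplus E^-$.*

*(c) Extend $Y$ to a local section of $F$ over $\mathcal R$. If $J\in V$ and $\xi=(J(0),\nabla_vJ(0))\in T_vTM$, then $\nabla_YJ(0)$ is the component of $\nabla_\xi Y$ normal to $F(v)$.*

*Proof.* By Lemma 3, the smooth flow $(v,Y)\mapsto(v_{sY},\dot\gamma_Y(s))$ on $TM\oplus TM$ is tangent to the total space of $F\to\mathcal R$. Let $\mathcal I$ be the maximal open interval of existence of our orbit in this total space, and put $D=\mathbb R\times\overline{\mathcal I}$.

By Lemma 3 and continuity, $\varphi$ is affine on $D$, and $F$ extends from the interior to a parallel bundle over $D$. The operators $R(a,\cdot)b$ preserve this bundle. Since the transpose of $R(a,\cdot)b$ is $R(b,\cdot)a$, they also preserve its orthogonal complement. We define $V$ on $D$ and first prove (a)–(c) there.

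Let $\xi=(x,y)$ with $x,y\perp F(v)$, and take a curve $v(\varepsilon)$ with velocity $\xi$. The maps $\varphi_{v(\varepsilon),Y(v(\varepsilon))}$ are affine on any given compact subset of $\mathbb R\times\mathcal I$ for small $\varepsilon$. Their variation field therefore satisfies (1), on all of $D$ by continuity. Its normal component belongs to $V$, has initial data $\xi$ along $\ell_0$, and satisfies (c). Thus restriction to $\ell_0$ is surjective.

Suppose $J\in V$ vanishes on $\ell_s$, where $s\in\overline{\mathcal I}$. By (3), $J$ is parallel along every $\ell_{s'}$. For $s'\in\mathcal I$, a parallel Jacobi field normal to $F$ is zero. Hence $J=0$. This proves (a) and (c).

A field stable along $\ell_s$ is a limit of elements of $V$ vanishing at $(t,s)$, with $t\to\infty$. By (2), it satisfies $\langle\nabla_vJ,J\rangle\le0$ throughout $D$, so it is stable along every $\ell_{s'}$. The same argument applies to unstable fields. On $\ell_0$, (N2) gives $E^+\cap E^-=0$. This proves (b).

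By (a) and (b), no line $\ell_s$ with $s\in\overline{\mathcal I}$ carries a nonzero parallel Jacobi field normal to $F$. So $v_{sY}\in\mathcal R$ for all such $s$. The orbit would therefore extend past any finite endpoint of $\mathcal I$. Hence $\mathcal I=\mathbb R$. $\square$

## 4. The rotational part of the Wronskian

Keep the notation of Proposition 4. For $J,I\in V$ and $a\in\mathbb R^2$, define a function on the plane by
$$\omega_a(J,I)=\langle\nabla_aJ,I\rangle-\langle J,\nabla_aI\rangle.$$
Wronskians are constant, so $\partial_a\omega_a=0$ for all $a$. Thus $\omega_v$ depends only on $s$, $\omega_Y$ depends only on $t$, and $\partial_t\omega_Y=-\partial_s\omega_v$. Consequently there is a constant skew form $\Omega$ on $V$ with
$$\omega_Y(t)=\omega_Y(0)+t\,\Omega,\qquad\omega_v(s)=\omega_v(0)-s\,\Omega.\tag{4}$$
Differentiating $\omega_Y$, and using (1) and the first Bianchi identity, we obtain at every point
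$$\Omega(J,I)=\langle\nabla_YJ,\nabla_vI\rangle-\langle\nabla_vJ,\nabla_YI\rangle+\langle R(J,I)v,Y\rangle.\tag{5}$$

Let $S$ be the set of $u\in TM\setminus0$ such that both $u$ and $-u$ are contracting.

**Proposition 5.** *If $v\in S$ and $v_Y\in S$, then $\Omega=0$.*

*Proof.* Put $\sigma=\omega_v(0)$, a symplectic form on $V$, and put
$$L(t)=\{J\in V:J(t,0)=0\}.$$
The spaces $E^+,E^-,L(t)$ are pairwise transverse Lagrangian subspaces for $\sigma$. Write $J=J^++J^-$ according to $V=E^+\oplus E^-$. Fix a Euclidean norm $\|\cdot\|$ on $V$.

**Step 1: $E^\pm$ are isotropic for $\Omega$ and for every $\omega_Y(t)$.**

By Proposition 4(b), $E^\pm$ are isotropic for every $\omega_v(s)$. By (4) they are isotropic for $\Omega$. So for $J,I\in E^+$, the number $\omega_Y(t)(J,I)$ is independent of $t$.

By Lemma 2, $J$ and $I$ tend to zero along both $\ell_0$ and $\ell_1$. Apply Lemma 1 on the geodesic $s\mapsto\varphi(t,s)$ and let $t\to\infty$. This gives $\omega_Y(J,I)=0$. For $E^-$, let $t\to-\infty$.

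**Step 2: a family of diagonalizable operators.**

Define $A(t)=A(0)+tT$ on $V$ by
$$\sigma(A(t)J,I)=\omega_Y(t)(J,I),\qquad \sigma(TJ,I)=\Omega(J,I).$$
Then $\sigma(A(t)J,I)=\sigma(J,A(t)I)$. The operator $A(t)$ preserves every $\sigma$-Lagrangian subspace that is isotropic for $\omega_Y(t)$. So it preserves $E^+$, $E^-$ and $L(t)$. It follows that $T$ preserves $E^\pm$.

On $L(t)$ put $q_t(J,I)=\sigma(J^+,I^-)$. This form is symmetric because the three spaces are Lagrangian, and nondegenerate because they are transverse. At $(t,0)$ we have $J^-=-J^+$, so
$$q_t(J,J)=-\langle\nabla_vJ^+,J^+\rangle+\langle\nabla_vJ^-,J^-\rangle\ge0.$$
Thus $q_t$ is positive definite. The operator $A(t)$ is self-adjoint for $q_t$, so it is diagonalizable over $\mathbb R$ on $L(t)$. The isomorphism $L(t)\to E^+$, $J\mapsto J^+$, commutes with $A(t)$.

**Step 3: the eigenvalues are constant.**

For $J\in L(t)$, evaluating the definition of $A(t)$ at $(t,0)$ gives $\nabla_v(A(t)J)=\nabla_YJ$ at that point.

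Suppose $A(t)J=\lambda J$, and put $w=Y-\lambda v$. Then both $J$ and $\nabla_wJ$ vanish at $(t,0)$. So $J$ vanishes on the line $(t,0)+\mathbb Rw$, and (3) gives
$$\nabla_YJ=\lambda\nabla_vJ\quad\text{on }\mathbb R^2.\tag{6}$$

The numbers $\lambda$ for which (6) has a nonzero solution in $V$ form a bounded set. Otherwise a limit of unit solutions would satisfy $\nabla_vJ=0$, contradicting $E^+\cap E^-=0$.

The coefficients of the characteristic polynomial of $A(t)|_{E^+}$ are therefore bounded polynomials in $t$, hence constant. Let $\lambda_1,\dots,\lambda_l$ be the distinct eigenvalues. Denote the eigenspaces by $E_i(t)\subset E^+$ and $L_i(t)\subset L(t)$. Their common dimension $\mu_i$ is independent of $t$, and $\sum\mu_i=m$.

**Step 4: there is a constant $C$, independent of $t$, such that**
$$\|TJ\|\le C\,|\nabla_vJ(t,0)|\qquad\text{for all }J\in L_i(t).\tag{7}$$

Put $w_i=Y-\lambda_iv$. The field $J$ vanishes on the line $\ell=(t,0)+\mathbb Rw_i$. On this line, $\nabla_{w_i}\nabla_vJ=R(w_i,J)v=0$, so $|\nabla_vJ|$ is constant there. Likewise, for $I\in L_j(t')$, the norm $|\nabla_vI|$ is constant on $\ell'=(t',0)+\mathbb Rw_j$.

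By (5) and (6), at every point of $\ell$,
$$\Omega(J,I)=(\lambda_i-\lambda_j)\langle\nabla_vJ,\nabla_vI\rangle.$$
If $i=j$, this is zero. If $i\ne j$, evaluate it at the intersection point of $\ell$ and $\ell'$. In both cases,
$$|\Omega(J,I)|\le|\lambda_i-\lambda_j|\,|\nabla_vJ(t,0)|\,|\nabla_vI(t',0)|.$$
There are no conjugate points, so $V=L(0)\oplus L(1)$. We can therefore let $I$ run through a fixed basis of $V$ taken from the spaces $L_j(0)$ and $L_j(1)$. This proves (7).

**Step 5: the right side of (7) is $o(1/t)$ along a sequence.**

For $0\neq P\in E^+$, let $J_t$ be the element of $L(t)$ with $J_t^+=P$. Put
$$B_tP=\nabla_vJ_t(t,0),\qquad f(t)=q_t(J_t,J_t)=\sigma(P,J_t)>0.$$
The map $B_t$ is linear in $P$.

Let $\dot J_t\in E^-$ be the derivative of the curve $t\mapsto J_t$ in $V$. Differentiating $J_t(t,0)=0$ gives $\dot J_t(t,0)=-B_tP$. Evaluating Wronskians at $(t,0)$, we find
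$$f'=\sigma(P,\dot J_t)=\sigma(J_t,\dot J_t)=-|B_tP|^2,\qquad f=-\langle P(t,0),B_tP\rangle.$$
Therefore
$$(1/f)'\ge|P(t,0)|^{-2}\longrightarrow\infty,$$
and $f(t)=o(1/t)$.

Summing over an orthonormal basis of $E^+$ gives $\int_t^{2t}\|B_\tau\|^2d\tau=o(1/t)$. Hence there are $t_\nu\to\infty$ with $t_\nu\|B_{t_\nu}\|\to0$.

If $P\in E_i(t)$, then $J_t\in L_i(t)$ and $TP=(TJ_t)^+$. So (7) yields
$$t_\nu\,\bigl\|T|_{E_i(t_\nu)}\bigr\|\longrightarrow0.\tag{8}$$

**Step 6: conclusion.**

Pass to a subsequence along which each $E_i(t_\nu)$ converges to a $\mu_i$-dimensional space $E_i^\infty$. For fixed $t$, we have
$$A(t)-\lambda_i=(t-t_\nu)T\quad\text{on }E_i(t_\nu).$$
By (8), $A(t)=\lambda_i$ on $E_i^\infty$ for every $t$. Thus $E_i^\infty=E_i(0)$, and $T$ vanishes on this space.

These spaces span $E^+$, so $\Omega(E^+,V)=0$. Step 1 gave $\Omega(E^-,E^-)=0$. Hence $\Omega=0$. $\square$

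## 5. Holonomy: proofs of Theorems A and C

Define a distribution of codimension $k$ on $\mathcal R$ by
$$\mathcal D_v=\{(x,y)\in T_vTM:y\perp F(v)\}.$$
It contains the horizontal distribution. It is invariant under the geodesic flow, because $\langle J',X\rangle$ is constant whenever $J$ is a Jacobi field and $X$ is a parallel Jacobi field.

We say that $\mathcal D$ is *involutive at $v$* if brackets of its sections lie in $\mathcal D$ at $v$. This is a closed condition in $\mathcal R$.

**Lemma 6.** *Suppose $v\in S$, and $F(v)$ is spanned by vectors $Y\notin\mathbb Rv$ with $v_Y\in S$. Then $\mathcal D$ is involutive at $v$.*

*Proof.* Extend such a $Y$ to a local section of $F$, and put $\theta(x,y)=\langle Y,y\rangle$. These one-forms cut out $\mathcal D$ near $v$, so it suffices to show that $d\theta=0$ on $\mathcal D_v$. For $\xi=(x,y)$ and $\eta=(x',y')$,
$$d\theta(\xi,\eta)=\langle\nabla_\xi Y,y'\rangle-\langle\nabla_\eta Y,y\rangle+\langle R(x,x')v,Y\rangle.$$

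Suppose first that $\xi\in\widetilde F_v$ and $\eta\in\mathcal D_v$. Then $y=0$, and Lemma 3 gives $\nabla_\xi Y\in F(v)$ and $R(v,Y)x=0$. So all three terms vanish.

It remains to consider $x,y,x',y'\perp F(v)$. Then $\xi,\eta$ are the initial data of fields $J,I\in V$. By Proposition 4(c) and (5), $d\theta(\xi,\eta)=\Omega(J,I)$. This is zero by Proposition 5. $\square$

Let $\mathcal O$ be the largest open subset of $\mathcal R$ on which $\mathcal D$ is involutive. It is invariant under the geodesic flow.

**Lemma 7.** *If $S$ is dense in an open set $O\subset TM\setminus0$, then $O\cap\mathcal R\subset\mathcal O$.*

*Proof.* By Lemma 2(b), $S$ is residual in $O$. Take a foliation box for $\widetilde F$ inside $O\cap\mathcal R$. By the Kuratowski–Ulam theorem, there is a residual set of plaques in each of which $S$ is dense. By the description of the plaques in Lemma 3, and since $k\ge2$, Lemma 6 applies at every point of $S$ in such a plaque. These points are dense in the box. $\square$

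For $v\in\mathcal O$ with footpoint $p$, define
$$\mathfrak g(v)=\{X\in\mathfrak{so}(T_pM):Xu\perp F(u)\text{ for all }u\in T_pM\text{ near }v\}.$$

**Lemma 8.** *The space $\mathfrak g(v)$ is a Lie algebra containing all curvature operators $R(x,y)$ at $p$. On each component of $\mathcal O$, these algebras form a smooth parallel subbundle of $\pi^*\mathfrak{so}(TM)$. Moreover,*
$$\mathfrak g(v)=\{X\in\mathfrak{so}(T_pM):\dim(\mathfrak g(v)x+\mathbb RXx)\le m\text{ for all }x\in T_pM\}.\tag{9}$$
*In particular, $\dim\mathfrak g(v)x\le m$ for all $x\in T_pM$.*

*Proof.* The vertical part $u\mapsto F(u)^\perp$ of $\mathcal D$ is involutive on $\mathcal O\cap T_pM$, so $\mathfrak g(v)$ is a Lie algebra. The bracket of the horizontal lifts of vector fields $x,y$ has vertical part $-R(x,y)u$ at $u$. Hence $R(x,y)\in\mathfrak g(v)$.

Inside $\mathcal O$, flows of horizontal lifts preserve $\mathcal D$. They act on the fibres of $TM$ by parallel transport. Therefore $\mathfrak g$ is parallel along horizontal curves in $\mathcal O$.

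Applying this to $t\mapsto\dot\gamma_v(t)$ shows that $\mathfrak g(v)v$ contains the image of every $R_v(t)$. These images span $F(v)^\perp$. Since $\mathfrak g(v)$ is finite-dimensional, there is a ball $B\subset T_pM\cap\mathcal O$ around $v$ with
$$\mathfrak g(v)u=F(u)^\perp\qquad\text{for all }u\in B.$$

On $B$, the condition $Xu\perp F(u)$ is therefore equivalent to $\dim(\mathfrak g(v)u+\mathbb RXu)\le m$. This is a system of polynomial equations in $u$. If it holds on a nonempty open set, it holds on all of $T_pM$. So for every $u\in B$, the algebra $\mathfrak g(u)$ equals the right side of (9). This proves (9), and shows that $\mathfrak g$ is locally constant along the fibres of $\pi$.

Every vector near $v$ arises from $B$ by parallel transport along a short radial geodesic. So $\mathfrak g$ is smooth. It is parallel in both horizontal and vertical directions. $\square$

We will use the following observation twice. Let $\mathfrak h\subset\mathfrak{so}(TM)$ be a parallel subbundle over an open set, containing all curvature operators. If $Y\perp\mathfrak hu$, then the parallel translate of $Y$ along $\gamma_u$ satisfies $\langle R(\cdot,\cdot)\dot\gamma_u,Y\rangle=0$. By the pair symmetry, $R(\dot\gamma_u,Y)=0$. Hence
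$$(\mathfrak hu)^\perp\subset\ker R_u(t)\quad\text{as long as }\gamma_u\text{ stays in that open set.}\tag{10}$$

**Lemma 9.** *If all orbits of the holonomy group in $T_pM$ have dimension at most $m$, then $M$ is standard.*

*Proof.* For a simply connected manifold $N$, let $c(N)$ be the least codimension of a holonomy orbit in a tangent space. By (10), $c(N)\le\operatorname{rank}N$. Both quantities are additive under Riemannian products.

By assumption $c(M)\ge k$, so $c(N)=\operatorname{rank}N$ for each de Rham factor $N$. Thus the holonomy group of an irreducible factor of rank at least two is not transitive on the unit sphere. By the Berger–Simons theorem [14], that factor is symmetric. It has no conjugate points, so it is of noncompact type. $\square$

### Proof of Theorem A

Put $W=\{v\ne0:\gamma_v(\infty)\in U\}$. The open set $O=W\cap(-W)$ is nonempty. By Lemma 2 and Baire's theorem, $S$ is dense in $O$, and $S\subset\mathcal R$. So $O\cap\mathcal R$ is nonempty, and it lies in $\mathcal O$ by Lemma 7.

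Choose a point $p$ and a small open ball $B$ of $S_pM$ contained in $O\cap\mathcal R$. Let $U_0\subset U$ be its set of endpoints, and put
$$K=\{\exp_p(tu):u\in B,\ t>0\},\qquad W_0=\{v\ne0:\gamma_v(\infty)\in U_0\}.$$
The radial unit vector field on $K$ takes values in $\mathcal O$. Pulling back $\mathfrak g$ by it gives a parallel bundle $\mathfrak h$ of Lie algebras over $K$. Its fibres contain the curvature operators and satisfy (9). We now extend $\mathfrak h$ over $M$.

By (N4), each $v\in W_0$ has a neighbourhood and a time $t_0$ such that $\gamma_{v'}([t_0,\infty))\subset K$ for all $v'$ in that neighbourhood. Define $\hat{\mathfrak h}(v)$ by transporting $\mathfrak h$ from $\gamma_v(t_0)$ back to $\pi v$ along $\gamma_v$. The result does not depend on $t_0$. So $\hat{\mathfrak h}$ is a smooth subbundle of $\pi^*\mathfrak{so}(TM)$ over $W_0$.

*Claim. If $v\in W_0$ is contracting, then $v\in\mathcal O$ and $\hat{\mathfrak h}=\mathfrak g$ near $v$.*

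Put $u_0=\dot\gamma_v(t_0)$. By Lemma 2(a), there are finitely many times $\tau_j\ge0$ such that $\bigcap_j\ker R_u(\tau_j)$ has dimension at most $k$ for $u=u_0$, and hence for all $u$ near $u_0$. This intersection contains $F(u)$. By (10) it also contains $(\mathfrak hu)^\perp$. Both have dimension at least $k$. Hence
$$u\in\mathcal R\quad\text{and}\quad F(u)^\perp=\mathfrak hu\qquad\text{for all }u\text{ near }u_0.\tag{11}$$

Near $u_0$, the distribution $\mathcal D$ is therefore spanned by the horizontal lifts $x^h$ and the vertical fields $X^\#(u)=(0,Xu)$, where $X$ is a section of $\mathfrak h$. Their brackets are
$$[x^h,y^h]=[x,y]^h-R(x,y)^\#,\qquad[x^h,X^\#]=(\nabla_xX)^\#,\qquad[X_1^\#,X_2^\#]=-[X_1,X_2]^\#.$$
All of these lie in $\mathcal D$. So $u_0\in\mathcal O$, and hence $v\in\mathcal O$.

For $u$ near $u_0$, (11) gives $\mathfrak h_{\pi u}\subset\mathfrak g(u)$. Conversely, if $X\in\mathfrak g(u)$, then $\dim(\mathfrak hx+\mathbb RXx)\le m$ for all $x\in T_{\pi u}M$ near $u$, and hence for all $x$. By (9), $X\in\mathfrak h_{\pi u}$. Thus $\mathfrak g=\pi^*\mathfrak h$ near $u_0$. Since $\mathfrak g$ is parallel along the geodesic flow, the claim follows.

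Contracting vectors are dense in $W_0$. By the claim, the smooth bundle $\hat{\mathfrak h}$ is parallel and contains the curvature operators on a dense open subset of $W_0$. By continuity, it has both properties on all of $W_0$.

The submersion $W_0\to M$ is surjective and has connected fibres. So $\hat{\mathfrak h}$ descends to a parallel subbundle of $\mathfrak{so}(TM)$ over $M$ containing all curvature operators. By the Ambrose–Singer theorem, it contains the holonomy algebra. Its fibres are conjugate to those of $\mathfrak h$, so their orbits have dimension at most $m$. Lemma 9 completes the proof. $\square$

### Proof of Theorem C

We first show that $\mathcal O\ne\emptyset$. If $S$ is dense in a nonempty open set, this follows from Lemma 7.

Suppose instead that $S$ has positive measure. By Fubini's theorem in foliation boxes for $\widetilde F$, almost every $v\in S$ is a density point of $S$ within its plaque. Lemma 6 applies at every such $v$. The analytic tensor $\Lambda^2\mathcal D\to T\mathcal R/\mathcal D$ induced by the bracket thus vanishes on a set of positive measure. Hence it vanishes on a component of $\mathcal R$.

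By Lemma 8 and the Ambrose–Singer theorem, the holonomy orbits of some small ball in $M$ have dimension at most $m$. For an analytic metric, the local holonomy group equals the restricted holonomy group [12, Ch. II, §10]. Now apply Lemma 9. $\square$

## 6. Proof of Corollary B

**Lemma 10.** *If $v$ has a limit of rank $k$, then every vector asymptotic to $v$ is contracting.*

*Proof.* Let $M'=(\mathbb R^n,g')$ be the limit. It is complete, because the lines through $0$ are geodesics. Parallel Jacobi fields pass to the limit, so every geodesic of $M'$ has rank at least $k$. Thus $M'$ has rank $k$.

We check that $M'$ has no focal points. In $M'$, the norm of a Jacobi field is nondecreasing after a zero. So there are no conjugate points. Along any geodesic $\gamma$, the second fundamental form $U_a(t)$ at $\gamma(t)$ of the sphere centred at $\gamma(a)$ is therefore nonnegative for $a<t$. For $a'<a<t$, the difference $U_a(t)-U_{a'}(t)$ is nondegenerate, and it is positive for $t$ near $a$. It is therefore always positive definite. So $U_a(t)>0$, which means that there are no focal points.

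Let $c$ be a unit speed geodesic asymptotic to $\gamma_v$. A subsequence of the geodesics $c(t_i+\cdot)$ converges to a geodesic $c_\infty$ of $M'$ at bounded distance from $te_1$. By (N3) and Proposition 4, applied in $M'$, the geodesic $c_\infty$ has rank $k$.

Pass to a further subsequence so that $J(t_i+\cdot)$ converges for every stable field $J$ along $c$. The limit field has constant norm $\lim_{t\to\infty}|J(t)|$, so it is parallel. We obtain a linear map from the $n$-dimensional space of stable fields to a $k$-dimensional space. Its kernel consists of fields tending to zero and has dimension at least $n-k$. $\square$

To prove Corollary B, let $U$ be the open set of endpoints of the vectors in $O\cup(-O)$. By Lemma 10, there is a dense set of $\zeta\in U$ such that every ray ending at $\zeta$ is contracting. The endpoint map is open, so the hypothesis of Theorem A holds.

For the last assertion, suppose the recurrent vectors are dense in an open set $O$ of unit vectors of rank $k$. Write $g^t$ for the geodesic flow. For each $j\ge1$, consider the open set of $u\in O$ such that
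$$d(d\phi\,g^{-t}u,u)<1/j\quad\text{for some }t>j\text{ and some isometry }\phi.$$
It is dense in $O$, because it contains all sufficiently close late returns of each recurrent vector in $O$. By Baire's theorem, the recurrent vectors are also dense in $-O$. The first assertion now applies. $\square$

## 7. Proof of Theorem D

Put $r=n-k-1\ge2$ and $d=k+1$, so that $n=r+d$.

**Construction.** Choose infinitely many pairwise disjoint closed round caps in $\partial\mathbb H^r$ with dense union. To do so, run through a countable dense set, and add a small cap around each point not yet covered. The caps span a locally finite family of open half-spaces $H_i\subset\mathbb H^r$ with disjoint closures. Give each $H_i$ a label in $\{1,\dots,d\}$, using every label.

Choose a smooth, convex, nondecreasing function $h$ on $[0,\infty)$ with $h=1$ on $[0,\frac12]$ and $h=\sinh$ on $[2,\infty)$. Such a function is obtained by smoothing $\max(1,\sinh)$.

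On $H_i$, let $s$ be the distance to $\partial H_i$. Define $f_j:\mathbb H^r\to[1,\infty)$ to be $h(s)$ on the half-spaces with label $j$, and $1$ elsewhere. Let $M=\mathbb H^r\times\mathbb R^d$, with the metric
$$g=g_{\mathbb H^r}+\sum_{j=1}^df_j^2\,dz_j^2.$$
This metric dominates the product metric, so it is complete. It equals the product metric near
$$C=\Bigl(\mathbb H^r\setminus\bigcup_iH_i\Bigr)\times\mathbb R^d.$$

On $H_i\times\mathbb R^d$, where $H_i$ has label $j$, the metric is
$$ds^2+\cosh^2\!s\;g_{\mathbb H^{r-1}}+h(s)^2dz_j^2+\sum_{l\ne j}dz_l^2.\tag{12}$$
Its curvature operator is diagonal in an adapted orthonormal frame, with eigenvalues among
$$-1,\qquad -h''/h,\qquad -(h'/h)\tanh s,\qquad 0.$$
So $M$ is a Hadamard manifold. For $s>2$, the metric (12) is locally isometric to $\mathbb H^{r+1}\times\mathbb R^{d-1}$. Its local geometry depends only on $s$. Hence the curvature tensor of $M$ and all its derivatives are bounded.

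**Rank.** The set $C$ is closed and connected, and it has totally geodesic boundary. It is therefore convex. A geodesic meets $C$ in an interval, possibly empty, so it meets at most two of the components $H_i\times\mathbb R^d$ of the complement.

Thus every geodesic avoids at least $d-2$ labels. It lies in a region that splits off $d-2$ of the corresponding coordinates $z_j$ as a Euclidean factor. If the geodesic is not tangent to this factor, its translates in these coordinates sweep out a flat of dimension $d-1=k$. The remaining geodesics are limits of such geodesics, so they lie in $k$-flats too.

Now take a geodesic $\gamma$ in the totally geodesic submanifold $\mathbb H^r\times\{0\}$ that joins interior points of caps labelled $1$ and $2$. The unit fields $e_j=\partial_{z_j}/f_j$ are parallel along $\mathbb H^r\times\{0\}$. The Jacobi operator of $\gamma$ is negative on the directions of $\mathbb H^r$ normal to $\dot\gamma$, and it multiplies $e_j$ by $-(f_j\circ\gamma)''/f_j$. This coefficient vanishes identically exactly when $j\ge3$. The parallel Jacobi fields are therefore spanned by $\dot\gamma,e_3,\dots,e_d$. So $M$ has rank exactly $k$.

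**Holonomy.** Fix $p\in\mathbb H^r\times\{0\}$ in the interior of $C$. The curvature at $p$ shows that the holonomy algebra contains $\mathfrak{so}(T_p\mathbb H^r)$.

At a point with label $j$ where $h''>0$, the operator $R(\partial_s,e_j)$ is a nonzero multiple of $\partial_s\wedge e_j$. Transporting it to $p$ within $\mathbb H^r\times\{0\}$ gives an element $u_j\wedge e_j$ of the holonomy algebra, with $0\ne u_j\in T_p\mathbb H^r$.

Brackets with $\mathfrak{so}(T_p\mathbb H^r)$ then give all $u\wedge e_j$ with $u\in T_p\mathbb H^r$. Brackets of these give all $e_j\wedge e_l$. So the holonomy group is $SO(n)$.

The manifold is not symmetric, since it is locally $\mathbb H^r\times\mathbb R^d$ at some points and locally $\mathbb H^{r+1}\times\mathbb R^{d-1}$ at others.

**Decay.** If a ray from $p$ stays in $C$, then its $\mathbb H^r$-component is constant or ends outside all the open caps. Hence the closed set $C(\infty)$ is nowhere dense in $M(\infty)$. The vectors $v$ with $\gamma_v(\infty)\notin C(\infty)$ therefore form an open dense subset of $SM$.

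Along such a ray, the convex function $\operatorname{dist}(\cdot,C)$ is unbounded, so it tends to infinity. Thus a tail of the ray lies in one region $\{s>2\}$, with $s\to\infty$. This region is locally $\mathbb H^{r+1}\times\mathbb R^{d-1}$, and the hyperbolic component of the velocity is nonzero. So the ray carries $r=n-k-1$ independent Jacobi fields that decay exponentially. $\square$
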